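\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}\def\BR{\mathbb R}\def\BC{\mathbb C}
\def\e{\mathbf e}\def\ii{{\rm i}}\def\s{\mathsf s}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\Vol{\operatorname{Vol}}\def\CS{\operatorname{CS}}\def\WRT{\operatorname{WRT}}
\def\Zev{Z^{\rm ev}}\def\Phih{\widehat\Phi}\def\cW{\mathcal W}\def\cP{\mathcal P}

\begin{document}

\title{Quantum Modularity for Closed Hyperbolic 3-Manifolds of Arbitrarily Large Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum modularity of the Witten--Reshetikhin--Turaev invariants of every closed 3-manifold with a special shadow whose slopes are longer than a universal constant. These manifolds are hyperbolic. They include integer homology spheres of arbitrarily large volume, for which the result is Wheeler's quantum modularity conjecture, to all orders and for every denominator. In general the transformation relates the $\mathrm{SO}(3)$ invariant at $-1/\tau$ to the $\mathrm{SU}(2)$ invariant at $\tau$. The main new estimate is a sharp bound for quantum $6j$-symbols at roots of unity where single terms of Racah's sum exceed that bound. We also prove Wheeler's modularity and volume conjectures for the $\widehat Z$ series of a three-parameter family of hyperbolic homology spheres.
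\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Witten--Reshetikhin--Turaev (WRT) invariant of a closed 3-manifold is a function on roots of unity. Wheeler~\cite{Wh} conjectured that for a hyperbolic manifold it is a quantum modular form in the sense of Zagier~\cite{Zag}: its exponential growth near $q=1$ has the WRT invariant itself as coefficient. He made the same conjecture for the $q$-series $\widehat Z$ of~\cite{GM}, and he established both for the manifold $4_1(-1,2)$. To our knowledge no other closed hyperbolic manifold has been treated. In this paper we prove the first conjecture for a class of manifolds of unbounded complexity, defined by a local condition on a shadow. We prove the second for all long $-1/g$ surgeries on the Borromean rings.

\subsection{Asymptotics of quantum invariants}

Write $\e(x)=\exp(2\pi\ii x)$ and let $\tau=N/c$ tend to infinity with $c$ fixed. For $c=1$ the WRT invariant at $\e(-1/\tau)$ grows at most polynomially. For $c=2$, Chen and Yang~\cite{CY} conjectured exponential growth governed by the complex volume. Their conjecture is known for surgeries on the figure-eight knot~\cite{Oht,WY1} and, by work of Shen~\cite{Shen}, for long integral fillings of a fixed fundamental shadow link complement; see also~\cite{MWYY,MWY}. Shen's theorem concerns the same kind of manifolds as ours and is the closest earlier result. The following conjecture covers all $c$ at once. We state it for homology spheres, normalised by $\WRT(S^3;q)=1$.

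\begin{Conjecture}[Wheeler~\cite{Wh}]\label{conj}
Let $M$ be a hyperbolic integer homology sphere with complex volume $V$. There are $d\in\frac12\BZ$ and $\Phi\in\BC[[\hbar]]$ such that, as $\tau\to\infty$ through rationals of bounded denominator,
\[
 \WRT(M;\e(-1/\tau))\sim\tau^{d}\exp\Bigl(\frac{V\tau}{2\pi\ii}\Bigr)\Phi\Bigl(\frac{2\pi\ii}{\tau}\Bigr)\,(1-\e(\tau))\WRT(M;\e(\tau)).
\]
For $\tau\in\BZ$ this means that the left side is $o(\exp(V\tau/2\pi\ii))$.
\end{Conjecture}

Wheeler's modularity conjecture for $\widehat Z$ asks for an expansion of the same shape for the quotient $\widehat Z(\e(-1/\tau))/\widehat Z(\e(\tau))$ as $\tau\to\infty$ horizontally in the upper half plane. His volume conjecture for $\widehat Z$ asks for growth like $\tau^d\exp(V\tau/2\pi\ii)$ along rays of small positive slope. Versions for knots and for other geometries are discussed in~\cite{BD,GZ,PS}.

\subsection{Modularity theorems}

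Every closed oriented 3-manifold is described by a special shadow. This is a special polyhedron $\cP$ with a gleam $g_f\in\frac12\BZ$ on each region $f$. If $f$ has $k_f$ corners, put
\[
 \ell_f^2=\frac{k_f^2+4g_f^2}{2k_f}\ \geq\ \max\bigl(2|g_f|,\,k_f/2\bigr).
\]
The number $\ell_f$ is the normalised length of a Dehn filling slope. Let $Z(t)$ be Turaev's shadow state sum at $q=\e(t)$, and let $\Zev(t)$ be its part with even colours; see~\eqref{eq:Z}. Up to standard elementary factors, these are the $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ WRT invariants.

\begin{Theorem}\label{thm:wrt}
There is a universal constant $\ell_0$ with the following property. Suppose that $M$ has a special shadow $\cP$ with $\ell_f\geq\ell_0$ for all $f$. Then $M$ is hyperbolic, and there are $\delta>0$ and a function $\Phih$ with an asymptotic expansion
\begin{equation}\label{eq:Phi}
 \Phih(\tau)\sim\tau^{\chi/2}\exp\Bigl(\frac{V\tau}{2\pi\ii}\Bigr)\Phi\Bigl(\frac{2\pi\ii}{\tau}\Bigr),\qquad \Phi\in\BC[[\hbar]],\quad\Phi(0)\neq0,
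\end{equation}
such that, as $\tau\to+\infty$ through rationals of bounded denominator,
\[
 \Zev(-1/\tau)=\Phih(\tau)\bigl(Z(\tau)+O(e^{-\delta\tau})\bigr).
\]
Here $\chi$ is the Euler characteristic of $\cP$, and $V\equiv\ii(\Vol(M)+\ii\CS(M))$ modulo $\frac{\pi^2}2\BZ$.
\end{Theorem}

The sign of $\CS$ depends on an orientation convention, which we fix in Section~\ref{sec:vol}. When $\cP$ is acyclic, $M$ is an integer homology sphere and $Z(t)=\Zev(t)=2\sin(\pi t)\WRT(M;\e(t))$. Absorbing $e^{-\pi\ii\tau}$ into the exponential gives the following.

\begin{Corollary}\label{cor}
Conjecture~\ref{conj} holds, with $d=3/2$ and $\Phi(0)\ne0$, for the boundary of every acyclic special shadow with all $|g_f|\geq\ell_0^2/2$. These homology spheres have arbitrarily large volume.
\end{Corollary}

For the last claim, take special spines of the 3-ball with many vertices and large gleams, and use~\eqref{eq:drop}. Theorem~\ref{thm:wrt} also applies with zero gleams, that is, to the Turaev--Viro invariants of ideal triangulations whose edges all have degree at least $2\ell_0^2$.

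Now let $M_g$ be the homology sphere obtained by $(-1/g_1,-1/g_2,-1/g_3)$ surgery on the Borromean rings. It is also $-1/g_3$ surgery on a double twist knot. Let $\widehat Z(\tau)$ be the series~\eqref{eq:Zhat}, which is the Gukov--Manolescu series of $M_g$ at $q=\e(\tau)$ up to a constant and a power of $q$.

\begin{Theorem}\label{thm:zhat}
There is $g_0$ such that for integers $g_1,g_2,g_3\geq g_0$ the following holds. There are $\theta,\delta>0$ and a function $\Phih$ as in~\eqref{eq:Phi}, with $\chi=1$ and $V\equiv\ii(\Vol(M_g)+\ii\CS(M_g))$ modulo $\frac{\pi^2}2\BZ$, such that for every $y_0>0$
\[
 \widehat Z(-1/\tau)=\Phih(\tau)\bigl(\widehat Z(\tau)+O(e^{-\delta|\tau|})\bigr)\qquad\text{as $\tau\to\infty$ with }y_0\leq\Im\tau\leq\theta\Re\tau .
\]
\end{Theorem}

For bounded $\Im\tau$ this is the modularity conjecture for $\widehat Z$. On a ray, $\widehat Z(\tau)$ is a monomial in $q$ times $1+O(q)$, and we obtain the volume conjecture for $\widehat Z$.

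\subsection{Methods and scope}

We split each sum into cells of size $\tau$ and factorise the quantum factorials in each cell. This idea is taken from~\cite{BD,GZ,Wh}. The cells are indexed by the colourings of the state sum at $\tau$, which explains why the invariant reappears. The zero Fourier mode must cancel, as in~\cite{Oht,WY1}. That needs an exponentially accurate reflection symmetry of the $6j$-symbol. For $c=2$ such symmetries appear in~\cite{Shen,MWY}, and we derive one for all $\tau$ from Sears' transformation.

The essential new difficulty appears for $c\geq3$. For $c=2$ the $6j$-symbol is bounded by estimating each term of Racah's sum~\cite{BDKY}. For $c\geq3$ some terms are exponentially larger than the bound we need. We control the cancellation with an approximate recurrence in the level, in the spirit of the Poincar\'e--Perron theorem.

We do not prove Conjecture~\ref{conj} in general. Our constants $\ell_0$ and $g_0$ are not explicit, and short fillings such as $4_1(-1,2)$ are not covered. We make no claim about the topological invariance of $\widehat Z$.

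\section{The manifolds and their invariants}

\subsection{Shadows}\label{sec:shadow}

A special polyhedron $\cP$ has $n\geq1$ vertices, $2n$ edges, and a set $\mathcal F$ of regions, which are discs. Three regions meet along an edge. Six meet at a vertex, counted with multiplicity, and we picture them as the edges of a tetrahedron. We write $\bar i$ for the edge opposite to $i$. Along the boundary of a region $f$ there are two other wings. The gleam $g_f$ is an integer if they return to themselves after a circuit of $\partial f$, and half an odd integer if they are exchanged~\cite{Tur}.

Costantino and Thurston~\cite{CT} showed that the corresponding 3-manifold $M$ is a Dehn filling of a hyperbolic manifold $X$, a fundamental shadow link complement. It is glued along thrice-punctured spheres from $n$ blocks, each made of two regular ideal octahedra. There is one cusp for each region. It is tiled by $2k_f$ unit squares, and the filling slope has length $(k_f^2+4g_f^2)^{1/2}$.

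\subsection{The WRT invariant}

Put $\{m\}_t=2\sin(\pi mt)$ and $\{m\}_t!=\{1\}_t\cdots\{m\}_t$. Let $t\in\BQ$ have denominator $r$. A triple of spins $a_i\in\frac12\BZ_{\geq0}$ is \emph{$r$-admissible} if it satisfies the triangle inequalities and $T=a_1+a_2+a_3$ is an integer $\leq r-2$. For six spins on a tetrahedron, let $T_0,\dots,T_3$ be the sums around the faces and $Q_1,Q_2,Q_3$ the sums around the quadrilaterals. Define
\[
 \Delta_t=(-1)^T\frac{\prod_{i=1}^3\{T-2a_i\}_t!}{\{T+1\}_t!},\qquad
 R_t=\sum_{z=\max T_i}^{\min Q_j}\frac{(-1)^z\{z+1\}_t!}{\prod_i\{z-T_i\}_t!\prod_j\{Q_j-z\}_t!},
\]
and
\begin{equation}\label{eq:Z}
 Z(t)=\sum_{a}\ \prod_{f}(-1)^{2a_f}\{2a_f+1\}_t\;\e\bigl(g_f(t\,a_f(a_f+1)-a_f)\bigr)\prod_{\rm edges}\Delta_t\prod_{\rm vertices}R_t .
\end{equation}
The sum is over the assignments of spins to regions that are $r$-admissible along every edge. It is empty for $r=1$. The sum $\Zev$ is restricted to integer spins.

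The quotient $Z(t)/\{1\}_t^\chi$ is the shadow state sum at $A=\e(-t/4)$. When $A$ is a primitive $4r$-th root of unity, the $\mathrm{SU}(2)$ invariant with $\WRT(S^3)=1$ is $\kappa^{-\sigma}\eta^{\chi-1}Z(t)/\{1\}_t^\chi$. Here $\kappa,\eta$ are the usual constants of the theory and $\sigma$ is the signature of the 4-dimensional thickening of $\cP$~\cite{Tur,CM}. For odd $r$, the $\mathrm{SO}(3)$ invariant is obtained in the same way from $\Zev$.

We will use the identities
\begin{equation}\label{eq:quad}
 T^2+\sum_i(T-2a_i)^2=4\sum_ia_i^2,\qquad
 z^2+\sum_i(z-T_i)^2+\sum_j(Q_j-z)^2=8z^2-8z\sum_ia_i+4\sum_{i\leq j}a_ia_j .
\end{equation}
They imply $\Zev(t+1)=(-1)^\chi\Zev(t)$. The regions with non-integral spin form a cycle modulo~2. So for acyclic $\cP$ we have $Z=\Zev=\{1\}_t\WRT(M;\e(t))$ for all $t\in\BQ$.

The normalised $6j$-symbol is $\omega_t(a)=R_t\prod_{\rm faces}|\Delta_t|^{1/2}$. The last two products in~\eqref{eq:Z} equal $\prod_{\rm edges}\operatorname{sgn}\Delta_t\prod_{\rm vertices}\omega_t$.

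\subsection{The $\widehat Z$ series}

Park's series for the Borromean rings~\cite{Park1,Park2}, expanded by the $q$-binomial theorem, is $\sum_{a\in\BZ_{\geq0}^3}f_a\prod_ix_i^{a_i+1/2}$ up to sign, where
\[
 f_a(t)=\sum_{k=0}^{\min a_i}\frac1{\{k\}_t!^2\,\{2k\}_t!}\prod_{i=1}^3\frac{\{a_i+k\}_t!}{\{a_i-k\}_t!}.
\]
These are Laurent polynomials in $q=\e(t)$ of degree $O(|a|^2)$. For example, $f_{111}=3-q^2-q^{-2}$. The surgery formula of~\cite{GM} multiplies by $x^{1/2g}-x^{-1/2g}$ and sends $x^m$ to $q^{gm^2}$. Up to a constant and a power of $q$, it gives
\begin{equation}\label{eq:Zhat}
 \widehat Z(t)=\sum_{a\in\BZ_{\geq0}^3}f_a(t)\prod_{i=1}^3\{2a_i+1\}_t\;\e\bigl(g_it\,a_i(a_i+1)\bigr),\qquad \Im t>0 .
\end{equation}
For large $g_i$ this converges, and the term $a=0$ contains the lowest power of $q$.

\section{Asymptotics of the $6j$-symbol}

Let $D$ be the Bloch--Wigner function and $L(x)=D(\e(x))/2\pi=-\int_0^x\log|2\sin\pi s|\,ds$ for real $x$. On the strip $0<\Re x<1$, $L$ denotes the analytic continuation. Put $W_0=8L(\frac14)=v_8/\pi$, where $v_8$ is the volume of the regular ideal octahedron. Differentiation shows that for $0\le\phi\le\frac12$ and real $x$,
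\begin{equation}\label{eq:elem}
 2L(\phi+\tfrac12)\leq L(\phi+x)+L(\phi-x)\leq2L(\phi),\qquad L(\phi)-L(\phi+\tfrac12)\leq2L(\tfrac14).
\end{equation}
Equality holds in the last bound only for $\phi=\frac14$. For that $\phi$, the first two are equalities only for $x\equiv\frac12$ and $x\equiv0$ respectively.

In this section $\tau=N/c$ is in lowest terms and $c$ is fixed. Implied constants may depend on $c$. Comparison of a sum with an integral gives
\begin{equation}\label{eq:crude}
 \log\bigl|\{m\}_{1/\tau}!\bigr|=-\tau L(m/\tau)+O(\log\tau),\qquad 0\leq m<N .
\end{equation}
Write an integer spin as
\begin{equation}\label{eq:cell}
 a+\tfrac12=(\alpha+\tfrac12)\tau+y,\qquad \alpha\in\tfrac12\BZ,\qquad \xi=y/\tau,\qquad|\xi|\leq\tfrac14 .
\end{equation}
Six integer spins are \emph{$\rho$-octahedral} if all $|\xi_i|\leq\rho$ and the $\alpha_i$ have integer sum around each face. For small $\rho$ and large $\tau$, such spins are $N$-admissible exactly when the $\alpha_i$ are $c$-admissible.

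\begin{Proposition}\label{prop:6j}
For all small $\rho$ there are $\delta_0>0$ and holomorphic functions $W$, $B_\tau$ on the polydisc $|\xi_i|\leq\rho$ in $\BC^6$, all independent of $c$, with the following properties.
\begin{enumerate}
\item[(a)] $W$ and $B_\tau$ are even in each variable. Uniformly, $B_\tau\sim e^{\tau W}(b_0+b_1\tau^{-1}+\cdots)$ with $b_0$ nowhere zero. Moreover $W=W_0-\pi\sum\xi_i^2+E$, where $E(0)=0$ and the Hessian of $E$ has norm at most~$1$.
\item[(b)] If $a$ is admissible and $\rho$-octahedral, then $\Delta_{1/\tau}(a)$ and $\Delta_\tau(\alpha)$ have opposite signs on each face, and
\begin{equation}\label{eq:6j}
 \omega_{1/\tau}(a)=-(-1)^{\sum_i2a_i\alpha_{\bar i}}\,\tau^{-1/2}\,\omega_\tau(\alpha)\,B_\tau(\xi)+O\bigl(e^{\tau(W_0-\delta_0)}\bigr).
\end{equation}
\item[(c)] All other admissible integer spins satisfy $\omega_{1/\tau}(a)=O(e^{\tau(W_0-\delta_0)})$.
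\end{enumerate}
\end{Proposition}

The proof occupies the next three subsections. It uses the double sine function $S$ and its centred version $\s$ from Appendix~\ref{app:S}.

\subsection{Near the octahedral points}

Let $Y_0,\dots,Y_3$ be the sums of the $y_i$ around the faces, and $Y'_1,Y'_2,Y'_3$ the sums around the quadrilaterals. Put $Y'_0=0$ and $m_{ij}=Y'_j-Y_i$. On a face, apply~\eqref{eq:fac} to the four factorials. The first identity in~\eqref{eq:quad}, polarised in $a$ and $\alpha$, shows that the bilinear part of the sign is trivial. We get
\[
 \Delta_{1/\tau}(a)=-\tau\,\Delta_\tau(\alpha)\,\frac{\s(y_1+y_2+y_3)}{\s(y_1+y_2-y_3)\,\s(y_2+y_3-y_1)\,\s(y_3+y_1-y_2)} .
\]
The last quotient is positive, and its product over the four faces is $\prod_{i,j}\s(m_{ij})^{-1}$.

In Racah's sum write $z=\zeta\tau+\frac74(\tau-1)+u$ with $\zeta\in\BZ$ and $|u|\leq\tau/2$. By~\eqref{eq:crude}, for $\xi=0$ the terms of $\omega_{1/\tau}$ have exponential rate $4L(\frac14+u/\tau)+4L(\frac14-u/\tau)$. By~\eqref{eq:elem} and continuity, for small $\rho$ the terms with $|u|>\tau/8$ are $O(e^{\tau(W_0-\delta_1)})$ for some $\delta_1>0$.

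The windows $|u|\leq\tau/8$ correspond to the terms $\zeta$ of $R_\tau(\alpha)$. In a window,~\eqref{eq:fac} shows that the term $z$ of $R_{1/\tau}(a)$ equals the term $\zeta$ of $R_\tau(\alpha)$ times
\[
 -(-1)^{\sum_i2a_i\alpha_{\bar i}}\,\tau^{-3}h(u),\qquad h(u)=\prod_{i=0}^3S\Bigl(\frac{\tau+3}4+u-Y_i\Bigr)S\Bigl(\frac{\tau+3}4+Y'_i-u\Bigr).
\]
The sign comes from the second identity in~\eqref{eq:quad}. Its polarisation is congruent modulo~2 to $\sum_{i\neq j}2a_i\alpha_j$, and the four $\alpha_j$ adjacent to an edge have integer sum.

Apply~\eqref{eq:plana} on a rectangle of height $\sigma\tau$, with $\sigma$ small. On the horizontal sides the kernel gains $e^{-2\pi\sigma\tau}$, while $h$ grows by only $e^{O(\sigma^2\tau)}$. On the vertical sides $h$ is exponentially below its maximum. So the sum over a window can be replaced by an integral, and~\eqref{eq:6j} holds with $B_\tau$ replaced by
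\[
 \widetilde B_\tau(\xi)=\tau^{-1/2}\prod_{i,j}\s(m_{ij})^{-1/2}\int_{-\tau/8}^{\tau/8}h(u)\,du .
\]
By~\eqref{eq:Sasym} and the saddle point method, $\widetilde B_\tau$ has an expansion as in (a) on a small complex polydisc. Its exponent is
\begin{equation}\label{eq:W}
 W(\xi)=\operatorname*{crit}_{x}\sum_{i=0}^3\Bigl[L\Bigl(\frac14+x-\frac{Y_i}\tau\Bigr)+L\Bigl(\frac14+\frac{Y'_i}\tau-x\Bigr)\Bigr]-\frac12\sum_{i,j}L\Bigl(\frac12+\frac{m_{ij}}\tau\Bigr).
\end{equation}
Since $L''(\frac14)=-\pi$ and $L''(\frac12)=0$, the identity~\eqref{eq:quad} gives $W=W_0-\pi\sum\xi_i^2+O(|\xi|^3)$.

\subsection{The reflection symmetry}

\begin{Lemma}\label{lem:refl}
Let $\xi^*$ be $\xi$ with one coordinate $\xi_e$ negated. There are $\rho,\delta_2>0$ such that $\widetilde B_\tau(\xi)-\widetilde B_\tau(\xi^*)=O(e^{\tau(W_0-\delta_2)})$ for real $\xi$ with all $|\xi_i|\leq\rho$.
\end{Lemma}

\begin{proof}
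Number the sums so that $Y_2,Y_3,Y'_2,Y'_3$ are those containing $y_e$. Then
\begin{equation}\label{eq:YY}
 Y_2+Y_3=2y_e+Y'_1,\qquad Y'_2+Y'_3=2y_e+Y_0+Y_1 .
\end{equation}
First suppose that $m=\frac{\tau-1}2-Y_0$ is an integer. Put $p_i=Y_0-Y_i$ and $k=\frac{\tau-1}4+u-Y_0$. Then $h=\prod_{i=0}^3S(1+p_i+k)S(1+Y'_i+m-k)$. As in the previous subsection, now using~\eqref{eq:Sbound}, we may replace $\int h$ by the sum over $k=0,\dots,m$. With $(x)_k=\prod_{j<k}\{x+j\}_{1/\tau}$, this sum is
\[
 \Pi\cdot\prod_{i=0}^3\s(m_{i0})\s(m_{0i}),\qquad \Pi=\prod_{i=0}^3(1+p_i)_m\ \sum_{k=0}^m\prod_{i=0}^3\frac{(-m-Y'_i)_k}{(1+p_i)_k}.
\]
Write $[a,b,c';d,e,f]=\sum_{k}\frac{(-m)_k(a)_k(b)_k(c')_k}{(1)_k(d)_k(e)_k(f)_k}$. Sears' transformation~\cite[(III.15)]{GR} says that if $d+e+f\equiv a+b+c'+1-m$ modulo $2\tau$, then
\[
 (e)_m(f)_m\,[a,b,c';d,e,f]=(e-a)_m(f-a)_m\,[a,\,d-b,\,d-c';\,d,\,a+1-m-e,\,a+1-m-f].
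\]
The sum in $\Pi$ satisfies this condition, because $2+4m+\sum p_i+\sum Y'_i=2\tau$. Using $\{\tau-x\}=\{x\}$, we find that $\Pi$ is invariant under
\[
 p_i\mapsto2Y_0-Y'_1-p_i,\qquad Y'_i\mapsto2Y_0-p_1-Y'_i\qquad(i=2,3).
\]
By~\eqref{eq:YY}, this substitution followed by the exchange of the indices $2$ and $3$ is $y_e\mapsto-y_e$. The reflection exchanges $m_{20},m_{30},m_{02},m_{03}$ with $-m_{31},-m_{21},-m_{13},-m_{12}$ and fixes the other $m_{ij}$. Since $\s(-y)=\s(y)^{-1}$, it also fixes $\prod_i\s(m_{i0})\s(m_{0i})\prod_{i,j}\s(m_{ij})^{-1/2}$.

So $H=e^{-\tau W_0}(\widetilde B_\tau(\xi)-\widetilde B_\tau(\xi^*))$ is $O(e^{-\delta_1\tau})$ at small real points with $m\in\BZ$, after decreasing $\delta_1$. Everywhere $H=O(e^{C\tau\max|\xi_i|^2})$. Given a real $\xi$ with all $|\xi_i|\leq\rho$, restrict $H$ to the complex line through $\xi$ in a coordinate direction that occurs in $Y_0$. The points with $m\in\BZ$ have spacing $1/\tau$ on this line. Interpolate at the $\lfloor\rho\tau\rfloor$ nearest ones. The Lebesgue constant is at most $2^{\rho\tau}$, and Hermite's remainder formula on a circle of radius $4\rho$ gives
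\[
 H(\xi)=O\bigl(2^{\rho\tau}e^{-\delta_1\tau}+3^{-\rho\tau}e^{25C\rho^2\tau}\bigr).
\]
This is exponentially small when $\rho$ is small.
\end{proof}

It follows that $W$ and the $b_j$ are even near $0$ in $\BR^6$, and hence in $\BC^6$. Define $B_\tau$ as the average of $\widetilde B_\tau$ over all sign changes. Parts (a) and (b) of Proposition~\ref{prop:6j} follow.

\subsection{Away from the octahedral points}

Put $Q_0=N-2$. Since $\{N-1\}_{1/\tau}!=\pm N$ and $\{N-j\}_{1/\tau}=(-1)^{c+1}\{j\}_{1/\tau}$,
\begin{equation}\label{eq:sym}
 |\omega_{1/\tau}|=\frac1N\prod_{i,j=0}^3\bigl|\{Q_j-T_i\}!\bigr|^{1/2}\ \biggl|\sum_z\frac{(-1)^{cz}}{\prod_{i=0}^3\{z-T_i\}!\,\{Q_i-z\}!}\biggr| .
\end{equation}
We drop the subscript $1/\tau$ here. We bound this expression for all integers with $Q_j\geq T_i$ and $\sum Q_j-\sum T_i=N-2$.

Suppose that $T_i/\tau\to\theta_i$ and $Q_j/\tau\to\phi_j$. Let $\mathfrak r(\theta,\phi)$ be the supremum of $\limsup\tau^{-1}\log|\omega_{1/\tau}|$ over such sequences. Put $x_i=\e(\theta_i)$ and $x'_j=\e(\phi_j)$, so that $\prod x_i=\prod x'_j$. Define
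\begin{gather*}
 F(X)=\sum_iD(X/x_i)-\sum_jD(X/x'_j),\qquad \Sigma=\sum_{i,j}D(x'_j/x_i),\\
 P(X)=\prod_i(X-x_i)-\prod_j(X-x'_j).
\end{gather*}
Regard $P$ as a binary quartic. Unless it vanishes identically, its roots are $0,\infty,X_+,X_-$. Let $\mathfrak m$ be the maximum of $\frac1{2\pi}(F(X)-\frac12\Sigma)$ over the zeros $X\in\mathbb{CP}^1$ of $P$. This is an upper semicontinuous function of $(x,x')$.

\begin{Lemma}\label{lem:rm}
We have $\mathfrak r\leq\mathfrak m$.
\end{Lemma}

\begin{proof}
By~\eqref{eq:crude}, the prefactor in~\eqref{eq:sym} has rate $-\Sigma/4\pi$. If $\max\theta_i=\min\phi_j$, then the exponential $X$ of this number is a zero of $P$, and every term of the sum has rate $F(X)/2\pi$.

Otherwise $0<\phi_j-\theta_i<c$ for all $i,j$. For small $\sigma>0$, choose rationals $\theta^\circ_i\in(\theta_i-\sigma,\theta_i)$ and $\phi^\circ_j\in(\phi_j,\phi_j+\sigma)$, no two congruent modulo~1. Put $T_i^\circ=\lfloor\theta_i^\circ\tau\rfloor$ and $Q_j^\circ=\lfloor\phi_j^\circ\tau\rfloor$. The summand in~\eqref{eq:sym} is the summand for $(T^\circ,Q^\circ)$ times a product of at most $16\sigma\tau$ factors $\{\pm z+{\rm const}\}$. This product vanishes at the additional values of $z$.

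Expand the product into exponentials. The sum is then at most $2^{16\sigma\tau}\max|G_\tau(\nu)|$, where $G_\tau$ is the function of Lemma~\ref{lem:level} for $(\theta^\circ,\phi^\circ)$, and $|\nu-c/2|\leq8\sigma$. Apply that lemma with $d_0=\sigma$. As $\sigma\to0$, the points $\e(w)$ with $P_\nu(w)=0$ accumulate in $\mathbb{CP}^1$ only at zeros of $P$. Since $F$ is continuous on $\mathbb{CP}^1$, jointly in the parameters, the claim follows.
\end{proof}

\begin{Lemma}\label{lem:m}
We have $\mathfrak m<W_0$, unless all $x'_j/x_i$ equal $-1$ or all equal $-\ii$.
\end{Lemma}

\begin{proof}
If $P\equiv0$, then $F=\Sigma=0$. Otherwise we first recover the dilogarithm identity behind the Murakami--Yano formula~\cite{MY}. Let $\varrho=\prod(X-x_i)/(X-x'_i)$. Then $dF=\log|X|\,d\arg\varrho-\log|\varrho|\,d\arg X$. The product of the four roots of $\prod(X-x_i)-\lambda\prod(X-x'_j)$ is independent of $\lambda$ and has modulus~$1$. So the sum of $F$ over these roots is independent of $\lambda$. Comparing $\lambda=1$ with $\lambda=\infty$ gives $F(X_+)+F(X_-)=\Sigma$. Therefore
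\[
 F(X_+)-\tfrac12\Sigma=\tfrac12\bigl(F(X_+)-F(X_-)\bigr).
\]
The map $X\mapsto1/\bar X$ preserves $F$ and the roots of $P$. If $X_\pm$ are not on the unit circle, the right side is therefore zero. Otherwise rotate so that $X_\pm=\e(\pm\phi)$ with $0\leq\phi\leq\frac12$. By~\eqref{eq:elem}, the right side is at most $8\pi(L(\phi)-L(\phi+\frac12))\leq2\pi W_0$. Equality requires $x_i=1$ and $x'_j=-1$. The same argument applies to $X_-$.

At $X=0,\infty$ the value is $\frac12\sum D(x_i/x'_j)$. Split the sixteen ratios into four groups of four, each with product~1. In each group $\sum D\leq4D(\ii)=v_8$, with equality only if all four ratios are $\ii$. If the four ratios lie in the upper half plane, this follows from concavity. Otherwise it follows from $3\max D<v_8$.
\end{proof}

The second exceptional case already occurs for $c=3$. There the largest term of~\eqref{eq:sym} has rate $W_0+8L(\frac38)>W_0$. The next lemma removes this case.

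\begin{Lemma}\label{lem:special}
There is $\rho_1>0$, independent of $c$, with the following property. Suppose that all $\phi_j-\theta_i$ are within $\rho_1/10$ of $\frac34+\BZ$. Then $\mathfrak r(\theta,\phi)$ is at most the value of $\mathfrak r$ at the point obtained by adding $\rho_1$ to $\theta_0$ and $\phi_0$.
\end{Lemma}

\begin{proof}
Take nearby integer data with $\sum Q_j-\sum T_i=N$. Put $X=\e(z/\tau)$, $x_i=\e(T_i/\tau)$ and $x'_j=\e(Q_j/\tau)$. Let $\langle f\rangle$ be the sum in~\eqref{eq:sym} with $f(X)$ inserted. Shifting $z$ by one shows that $\langle\cdot\rangle$ kills $\prod\{z-T_i\}-(-1)^c\prod\{Q_j-z\}$. This function is a nonzero multiple of $X^{-2}P(X)$, which lies in the span of $X^{-1},1,X$.

The roots $X_\pm$ are close to $(1-\ii)x_0$ and $(1-\ii)x_0/2$, so $X_-=1/\bar X_+$. On the span of $X^{-1},1,X$ we thus have $\langle f\rangle=c_+f(X_+)+c_-f(X_-)$ for some $c_\pm$. The values $\langle\{Q_0-z\}\{Q_1-z\}\rangle$ and $\langle\{Q_0-z\}\{z-T_1\}\rangle$ are sums as in~\eqref{eq:sym}, with total $N-2$. The larger of the two is comparable to $|c_+|+|c_-|$.

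Increase $T_0$ and $Q_0$ by one, and mark the new objects with a tilde. Then $\langle\{Q_0+1-z\}X^{\pm1/2}\rangle^\sim=\langle\{z-T_0\}X^{\pm1/2}\rangle$. Hence $|c_+|+|c_-|$ is multiplied by $\mu(1+O(\tau^{-1}))$, where
\[
 \mu=\Bigl|\frac{X_+-x_0}{X_+-x'_0}\Bigr|=\Bigl|\frac{X_--x_0}{X_--x'_0}\Bigr|,\qquad \mu^2=\Bigl|\frac{P(x_0)}{P(x'_0)}\Bigr|=\frac{\prod_{j\neq0}|x_0-x'_j|}{\prod_{i\neq0}|x'_0-x_i|}.
\]
The prefactor in~\eqref{eq:sym} is multiplied by $\mu^{-1}(1+O(\tau^{-1}))$. After $\lfloor\rho_1\tau\rfloor$ steps, the product has changed by a factor bounded above and below.
\end{proof}

These three lemmas and compactness give the following. For each $\rho'>0$ there is $\delta_0>0$, independent of $c$, such that $\omega_{1/\tau}=O(e^{\tau(W_0-\delta_0)})$ unless all sixteen numbers $(Q_j-T_i)/\tau$ lie within $\rho'$ of $\frac12+\BZ$. Each $2a_i$ is a sum of two of the differences $Q_j-T_i$. So for small $\rho'$, the remaining spins are $\rho$-octahedral. This proves Proposition~\ref{prop:6j}.\qed

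\subsection{The potential and the complex volume}\label{sec:vol}

Fix $\rho$ and $\delta_0$ as in Proposition~\ref{prop:6j}. Choose $\epsilon\leq\rho/2$ with $101\epsilon^2\leq\delta_0$, and put $\ell_0^2=200/\epsilon^2$. For $\xi\in\BC^{\mathcal F}$, let $\xi_v\in\BC^6$ be its values at the vertex $v$. Define
\[
 \cW(\xi)=\sum_vW(\xi_v)+2\pi\ii\sum_f\bigl(\xi_f-g_f\xi_f^2\bigr).
\]

\begin{Lemma}\label{lem:saddle}
If all $\ell_f\geq\ell_0$, then $\cW$ has a nondegenerate critical point $\hat\xi$ with $|\hat\xi_f|\leq1/\ell_f$ and $0<\eta_f:=\Im\hat\xi_f\leq1/\ell_f^2$. On the polydisc of radius $\rho$,
\begin{equation}\label{eq:key}
 \Re\bigl(\cW(\xi)-\cW(\hat\xi)\bigr)\leq\sum_f\Bigl[-\bigl(\Re(\xi_f-\hat\xi_f)\bigr)^2+20\ell_f^2\bigl(\Im\xi_f-\eta_f\bigr)^2\Bigr].
\end{equation}
\end{Lemma}

\begin{proof}
Since $E$ is even, $|\partial_iE|\leq|\xi_i|$. The critical equations are
\[
 \xi_f=\frac{2\pi\ii+\partial_f\sum_vE(\xi_v)}{2\pi(k_f+2\ii g_f)} .
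\]
The right side maps the polydisc of radius $\epsilon$ to itself, so Brouwer's theorem gives a solution. It has the form $\hat\xi_f=\ii/(k_f+2\ii g_f+\vartheta_fk_f)$ with $|\vartheta_f|\leq1/2\pi$. The bounds on $\hat\xi_f$ and $\eta_f$ follow.

Put $\xi_f-\hat\xi_f=x+\ii y$. By Taylor's formula, the region $f$ contributes at most
\[
 -\pi k_f(x^2-y^2)+4\pi g_fxy+\tfrac12k_f(x^2+y^2)
\]
to the left side of~\eqref{eq:key}. Now use $4\pi|g_fxy|\leq k_fx^2+4\pi^2g_f^2y^2/k_f$. The same computation shows that the Hessian has negative definite real part.
\end{proof}

Taking $\xi=0$ gives
\begin{equation}\label{eq:drop}
 \Re\cW(\hat\xi)\geq nW_0-20\sum_f\ell_f^{-2}.
\end{equation}

\begin{Lemma}\label{lem:vol}
The manifold $M$ is hyperbolic, and $2\pi\cW(\hat\xi)\equiv\Vol(M)+\ii\CS(M)$ modulo $\frac{\pi^2\ii}2\BZ$.
\end{Lemma}

\begin{proof}
We use the deformation theory of~\cite{Cos}; see also~\cite{WY2}. For small positive $\xi_i$, the number $\pi W(\xi)$ in~\eqref{eq:W} is the volume of the hyperideal tetrahedron with dihedral angles $2\pi\xi_i$. The doubles of these tetrahedra deform the blocks of $X$. At the cusp $f$, the curve around the doubled edges has logarithmic holonomy $\mathsf u_f=4\pi\ii\xi_f$. The filling slope has logarithmic holonomy $\mathsf v_f=\lambda_f+g_f\mathsf u_f$, where $\lambda_f$ is the total length of these edges. We orient $M$ so that the signs are as stated. Schl\"afli's formula gives
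\begin{equation}\label{eq:hol}
 \mathsf v_f=2\pi\ii-\partial_f\cW .
\end{equation}
The shapes of the two octahedra in a block depend holomorphically on its six parameters, and blocks with matching parameters can be glued. So the structures extend to complex $\xi$ in a polydisc whose radius does not depend on $\cP$. We take $\rho$ smaller than this radius. Then~\eqref{eq:hol} holds on the polydisc.

At $\hat\xi$ we have $\mathsf v_f=2\pi\ii$. The completion is therefore a hyperbolic structure on $M$, whose core geodesics have complex lengths $-\mathsf u_f$. The formula of Neumann--Zagier and Yoshida~\cite{NZ,Yos} reads
\[
 (\Vol+\ii\CS)(M)\equiv(\Vol+\ii\CS)(X)+\sum_f\Bigl(\frac\ii4\int_0^{\hat\xi}(\mathsf v_f\,d\mathsf u_f-\mathsf u_f\,d\mathsf v_f)+\frac\pi2\mathsf u_f\Bigr)\pmod{\pi^2\ii}.
\]
By~\eqref{eq:hol}, the sum is $2\pi(\cW(\hat\xi)-\cW(0))$. Finally $\Vol(X)=2nv_8=2\pi\cW(0)$. Also $\CS(X)\in\frac{\pi^2}2\BZ$, because reflection in the blocks reverses the orientation of $X$.
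\end{proof}

\section{Quantum modularity}

\subsection{Proof of Theorem~\ref{thm:wrt}}\label{sec:proof}

The summand in~\eqref{eq:Z} is homogeneous of degree $\chi$ in the symbols $\{m\}_t$. So in $\Zev(-1/\tau)$ we may replace $\{m\}_{-1/\tau}$ by $\{m\}_{1/\tau}$, at the cost of a sign $(-1)^\chi$. With the notation~\eqref{eq:cell}, completing the square shows that a region has weight
\begin{multline}\label{eq:region}
 \{2a+1\}_{1/\tau}\,\e\Bigl(-g\frac{a(a+1)}\tau-ga\Bigr)=-\e\Bigl(\frac g4\Bigl(\tau-2+\frac1\tau\Bigr)\Bigr)\cdot(-1)^{2\alpha}\e\bigl(g(\tau\alpha(\alpha+1)-\alpha)\bigr)\\
 \cdot(-1)^{4ga\alpha}\cdot2\sin(2\pi\xi)\,\e(-g\tau\xi^2).
\end{multline}
The variable $y=\tau\xi$ runs over $\BZ+o$, where $o=\frac12-(\alpha+\frac12)\tau$. Note that
\begin{equation}\label{eq:dual}
 2\sin(2\pi o)=\{2\alpha+1\}_\tau .
\end{equation}

\emph{Step 1: main terms and errors.} Fix $\Lambda\in\frac1{4c}+\BZ$ with $\epsilon\tau\leq\Lambda<\epsilon\tau+1$. Call a region \emph{central} if $|y_f|<\Lambda$. Put $\xi^\circ_f=\xi_f$ for central regions and $\xi_f^\circ=0$ for the others. At each vertex write $\omega_{1/\tau}=\omega^{\rm main}+\omega^{\rm err}$. Here $\omega^{\rm main}$ is the main term of~\eqref{eq:6j} if the spins are $\rho$-octahedral and all six regions are central, and it is zero otherwise. We claim that
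\begin{equation}\label{eq:err}
 \omega^{\rm err}=O\bigl(e^{\tau(W(\xi^\circ_v)-\epsilon^2)}\bigr).
\end{equation}
Indeed $W(\xi_v^\circ)\geq W_0-100\epsilon^2$, which covers the errors in parts (b) and (c) of Proposition~\ref{prop:6j}. If the spins are $\rho$-octahedral but some region is not central, then $|\partial_iE|\leq|\xi_i|$ gives $W(\xi_v)\leq W(\xi_v^\circ)-\epsilon^2$.

Expand the product over the vertices, and let $U$ be the set of vertices that contribute $\omega^{\rm err}$. Call a region \emph{frozen} if it meets $U$, and \emph{free} otherwise. There are at most $6|U|$ frozen regions. Fix $U$, the spins of the frozen regions, and the $\alpha_f$ of the free regions. This can be done in polynomially many ways. The free $y_f$ then run independently over $(\BZ+o_f)\cap(-\Lambda,\Lambda)$. Admissibility and the signs of the $\Delta$'s do not depend on them.

\emph{Step 2: the signs cancel.} For a free region $f$, the signs in~\eqref{eq:6j} and~\eqref{eq:region} contribute $(-1)^{a_f\varsigma}$. Here $\varsigma=4g_f\alpha_f+\sum2\alpha_{\bar f}$, and the sum is over the regions opposite to $f$ at its corners. We show that $\varsigma$ is even.

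Follow one wing around $\partial f$. At a corner, the old wing, the new wing and the opposite region form a face of the tetrahedron. So the parity of $2\alpha$ on the wing changes by $2\alpha_{\bar f}$. After a circuit we return to the same wing if $2g_f$ is even, and to the other wing if $2g_f$ is odd. The parities of the two wings differ by $2\alpha_f$. Hence $\sum2\alpha_{\bar f}\equiv2g_f\cdot2\alpha_f$ modulo~2, as required.

\emph{Step 3: summation.} As a function of the free variables, the summand is now a constant times
\[
 \prod_{f\ \rm free}2\sin(2\pi\xi_f)\,\e(-g_f\tau\xi_f^2)\prod_{v\notin U}B_\tau(\xi_v).
\]
This is holomorphic and odd in each free variable. Apply~\eqref{eq:odd} in each of them, with rectangles of half-width $\Lambda$ and height $\tau\eta_f$. On the contours the kernels are $O(|\e(y_f)|)$. Together with~\eqref{eq:err}, this bounds the integrand by a power of $\tau$ times
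\[
 \exp\tau\bigl(\Re\cW(\xi)-\epsilon^2|U|\bigr),
\]
where the frozen coordinates of $\xi$ are the real numbers $\xi^\circ_f$.

Now use~\eqref{eq:key}, noting that $20\ell_f^2\eta_f^2\leq\epsilon^2/10$. A free variable on the top side of its rectangle contributes at most $0$. A free variable on a vertical side contributes at most $-\epsilon^2/4+\epsilon^2/10$. The frozen variables contribute at most $6|U|\epsilon^2/10$ in total. So every term is exponentially smaller than $e^{\tau\Re\cW(\hat\xi)}$, except those with $U=\varnothing$ and all variables on the top sides.

\emph{Step 4: the leading term.} For $U=\varnothing$, the $\alpha_f$ run over all $c$-admissible colourings. On a top side,~\eqref{eq:dual} shows that the kernel in~\eqref{eq:odd} is
\[
 -\ii\{2\alpha_f+1\}_\tau\,\e(y_f)\bigl(1+O(e^{-2\pi\eta_f\tau})\bigr).
\]
Collect the factors that depend on $\alpha$ from this kernel, from~\eqref{eq:region} and from Proposition~\ref{prop:6j}(b). They form exactly the summand of $Z(\tau)$. The remaining factor does not depend on $\alpha$. Up to an exponentially smaller error it equals
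\begin{equation}\label{eq:Phihat}
 \Phih(\tau)=(-\ii)^{|\mathcal F|}\,\e\Bigl(\frac{\sum g_f}4\Bigl(\tau-2+\frac1\tau\Bigr)\Bigr)\tau^{|\mathcal F|-n/2}\int\prod_f2\sin(2\pi\xi_f)\,\e\bigl(\tau(\xi_f-g_f\xi_f^2)\bigr)\prod_vB_\tau(\xi_v)\,d\xi ,
\end{equation}
where $\xi_f$ runs over $[-\epsilon,\epsilon]+\ii\eta_f$. By~\eqref{eq:key}, $\Re\cW$ has its only maximum on this contour at $\hat\xi$. The saddle point method gives~\eqref{eq:Phi}, with $\chi=|\mathcal F|-n$ and $V=2\pi\ii\,\cW(\hat\xi)-\pi^2\sum g_f$. The leading coefficient is nonzero, because $b_0\neq0$ and $\sin(2\pi\hat\xi_f)\neq0$. Lemma~\ref{lem:vol} identifies $V$.\qed

\subsection{Proof of Theorem~\ref{thm:zhat}}

The series~\eqref{eq:Zhat} has the shape of~\eqref{eq:Z}, with three regions and a single block $f_a$. Write $\tau=\tau_1+\ii\tau_2$, and put $\sigma=\Re(1/\tau)$ and $K=1+\max a_i/|\tau|$.

\emph{Localisation.} By~\eqref{eq:crudeH}, for large $g_0$ the term $(a,k)$ of $\widehat Z(-1/\tau)$ is at most
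\[
 \exp\bigl(\sigma^{-1}\Psi(\sigma a,\sigma k)-K^2\tau_2+O(\tau_2+\log^2|\tau|)\bigr),
\]
where
\[
 \Psi(a,k)=2L(k)+L(2k)-\sum_{i=1}^3\bigl(L(k+a_i)+L(k-a_i)\bigr).
\]
Use $L(2k)=2L(k)+2L(k+\frac12)$ and~\eqref{eq:elem}. For $0\leq k\leq\frac12$ we get $\Psi\leq4L(k)-4L(k+\frac12)\leq W_0$. For $\frac12\leq k\leq1$ we get $\Psi\leq W_0/2$. So $\Psi$ attains its maximum $W_0$ only at $a_i\equiv\frac12$, $k\equiv\frac14$ modulo~1.

Fix a small $\epsilon$, and let $\theta$ be small. We may keep only the terms with $K^2\tau_2\leq\tau_1$ and
\[
 a_i+\tfrac12=(\alpha_i+\tfrac12)\tau+y_i,\qquad k=\kappa\tau+u,\qquad|\Re y_i|\lesssim\epsilon\tau_1,\qquad|\Re u-\tau_1/4|\lesssim\tau_1/8,
\]
where $\alpha_i,\kappa\in\BZ$ and $\lesssim$ allows an error $O(1)$. The other terms total $O(e^{\tau_1(W_0-\delta_3)})$, where $\delta_3>0$ depends only on $\epsilon$. In the terms we keep, $\Im y_i$ and $\Im u$ are $O(\sqrt\theta\,\tau_1)$.

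\emph{Factorisation.} By~\eqref{eq:fac}, the term $k$ of $f_a(-1/\tau)$ equals the term $\kappa$ of $f_\alpha(\tau)$ times $\tau^{-3/2}h(u)$, where
\[
 h(u)=S(1+u)^2S(1+2u)\prod_{i=1}^3\s(y_i-u)\,\s(-y_i-u).
\]
All signs cancel, and $h$ is exactly even in each $y_i$. As before, the sum over $u$ can be replaced by an integral. Put $B_\tau=\tau^{-1/2}\int_{\tau/8}^{3\tau/8}h\,du$. This satisfies Proposition~\ref{prop:6j}(a) in three variables, with
\[
 W(\xi)=\operatorname*{crit}_x\Bigl[2L(x)+L(2x)+\sum_{i=1}^3\bigl(L(\tfrac12+\xi_i-x)+L(\tfrac12-\xi_i-x)\bigr)\Bigr],
\]
the critical point being near $x=\frac14$. So Lemma~\ref{lem:saddle} applies with $n=1$ and $k_f=1$. By~\eqref{eq:drop}, for large $g_0$ the discarded terms are exponentially smaller than $e^{\tau_1\Re\cW(\hat\xi)}$.

\emph{Summation.} Repeat Steps 3 and 4 of Section~\ref{sec:proof} with $U=\varnothing$. Use the contours that belong to the real number $\tau_1$, moving their vertical sides by $O(1)$ to avoid the lattices. The imaginary parts of $\tau$ and of the offsets $o_i$ change all bounds by a factor $e^{O(\sqrt\theta\,\tau_1)}$. This is harmless once $\theta$ is small in terms of $g$.

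The factors that depend on $(\alpha,\kappa)$ form the summand of $\widehat Z(\tau)$. Without the factors $\{2\alpha_i+1\}_\tau$, these summands are absolutely summable, uniformly for $\tau_2\geq y_0$, so the errors can be added. The terms of $\widehat Z(\tau)$ that are missing because $K^2\tau_2>\tau_1$ total $O(e^{-\delta\tau_1})$. We obtain the theorem, with $\Phih$ given by~\eqref{eq:Phihat} after replacing $\tau^{|\mathcal F|-n/2}$ by $\tau^2$. Its expansion starts with $\tau^{1/2}$.

\emph{The exponent.} Put $\mathsf T=\tan\pi x$ at the critical point. Write $\mathsf u_i=4\pi\ii\xi_i$ and $-\partial_iW=\ii\gamma_i$, and put $A_i=\tan(\gamma_i/2)$. Differentiating in $\xi_i$ gives $A_i=-\mathsf T\tanh(\mathsf u_i/4)$. The critical equation in $x$ becomes $\prod(\mathsf T^2-A_i^2)=\mathsf T^2\prod(1+A_i^2)$. After division by $\mathsf T^2+1$, it reads
\[
 \mathsf T^4-(1+A_1^2+A_2^2+A_3^2)\mathsf T^2-A_1^2A_2^2A_3^2=0 .
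\]
These are the equations relating the cone angles $\gamma_i$ and the lengths $-\mathsf u_i$ of the Borromean cone manifolds~\cite{Med}. So $-\partial_iW$ and $\mathsf u_i$ are the logarithmic holonomies of meridian and longitude, and~\eqref{eq:hol} holds for the filling slopes. The Borromean complement is amphichiral and has volume $2v_8$. The proof of Lemma~\ref{lem:vol} now identifies $V$.\qed

\appendix

\section{Modularity of the quantum factorial}\label{app:S}

The double sine function $S(y\,|\,\omega_1,\omega_2)$ is Faddeev's quantum dilogarithm up to a Gaussian factor. We recall its standard properties; see~\cite{KK,AK}. It is jointly meromorphic in its three arguments, symmetric in the periods, and homogeneous of degree~0. Its zeros lie at $-\BZ_{\geq0}\omega_1-\BZ_{\geq0}\omega_2$ and its poles at $\BZ_{>0}\omega_1+\BZ_{>0}\omega_2$. It satisfies
\[
 S(y+\omega_1)=\frac{S(y)}{2\sin(\pi y/\omega_2)},\qquad S(y)S(\omega_1+\omega_2-y)=1,\qquad S(\omega_1)=\sqrt{\omega_2/\omega_1}.
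\]
We write $S=S_\tau=S(\,\cdot\,|\,1,\tau)$ and $\s(y)=S(\frac{1+\tau}2+y)$. The two functional equations give, for integers $m,\kappa\geq0$,
\begin{equation}\label{eq:fac}
 \{m\}_{1/\tau}!\;S(1+m-\kappa\tau)=(-1)^{\kappa m}\sqrt\tau\;\{\kappa\}_\tau!\,.
\end{equation}
This is a form of the reciprocity law used in~\cite{BD,Wh}. Locally uniformly for $0<\Re x<1$, for bounded $b$ and small $\arg\tau$, there is a complete expansion in $1/\tau$,
\begin{equation}\label{eq:Sasym}
 \log S(\tau x+b)\sim\tau L(x)+(b-\tfrac12)L'(x)+\cdots .
\end{equation}
For real $\tau$, the first functional equation extends this to the bound
\begin{equation}\label{eq:Sbound}
 |S(\tau x)|\leq\tau^Ce^{\tau L(x)},\qquad-\tfrac14\leq x\leq\tfrac34 .
\end{equation}

Let $y_0\leq\Im\tau\leq\Re\tau$, $\sigma=\Re(1/\tau)$ and $K=1+m/|\tau|$. Then
\begin{equation}\label{eq:crudeH}
 \log\bigl|\{m\}_{1/\tau}!\bigr|=-\sigma^{-1}L(\sigma m)+O(K^2\Im\tau)+O_{y_0}(K\log|\tau|).
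\end{equation}
To see this, replace the sum of logarithms by an integral. The error is bounded by the total variation of the summand, which gives the last term. Then note that $\log|\sin\pi(x+\ii b)/\sin\pi x|$ is nonnegative, increases with $|b|$, and has mean $\pi|b|$ over a period.

Finally we need the change of level. For $p\in\BZ$,
\begin{equation}\label{eq:three}
 \frac{S_\tau(y)}{S_{\tau+1}(y+p)}=\pm S\Bigl(1+\frac y\tau-p\ \Big|\ 1,\,1+\frac1\tau\Bigr).
\end{equation}
For $p=0$, both sides satisfy the same equations under $y\mapsto y+1$ and $y\mapsto y+\tau+1$, and they agree at $y=1$. This proves~\eqref{eq:three} for irrational $\tau$, and hence for all $\tau>0$. The other values of $p$ follow from the functional equations.

As a function of $x=y/\tau$ and $1/\tau$, the right side of~\eqref{eq:three} is meromorphic near $1/\tau=0$. It is holomorphic and nonzero at $(x,0)$ unless $x\in\BZ\smallsetminus\{p\}$. Since $\frac d{dx}\log S(1+x\,|\,1,1)=-\pi x\cot\pi x$, the logarithm of its modulus at $1/\tau=0$ is
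\begin{equation}\label{eq:limit}
 -\frac{D(\e(x))}{2\pi}-(\Re x-p)\log|2\sin\pi x| .
\end{equation}

\section{Asymptotic methods}

\subsection{A summation formula}

Let $h$ be holomorphic on a rectangle whose horizontal axis is $[-\Lambda,\Lambda]$. Let $\gamma_\pm$ be the upper and lower halves of its boundary, run from $-\Lambda$ to $\Lambda$. Suppose that the boundary avoids $\BZ\pm o$. Summing over the points of $\BZ+o$ inside the rectangle, the residue theorem gives
\begin{equation}\label{eq:plana}
 \sum h(y)=\int_{-\Lambda}^\Lambda h\,dy+\int_{\gamma_+}\frac{h\,\e(y-o)}{1-\e(y-o)}\,dy+\int_{\gamma_-}\frac{h\,\e(o-y)}{1-\e(o-y)}\,dy .
\end{equation}
If $h$ is odd, the first integral vanishes and the other two combine to
\begin{equation}\label{eq:odd}
 \sum h(y)=\int_{\gamma_+}h(y)\,\frac{-2\ii\sin(2\pi o)\,\e(y)}{(1-\e(y-o))(1-\e(y+o))}\,dy .
\end{equation}

\subsection{A recurrence in the level}

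Fix $c$ and rationals $\theta_0,\dots,\theta_3,\phi_0,\dots,\phi_3$, no two congruent modulo~1, with $0<\phi_j-\theta_i<c$. For $\tau$ of denominator $c$, put $T_i=\lfloor\theta_i\tau\rfloor$ and $Q_j=\lfloor\phi_j\tau\rfloor$. Define
\begin{gather*}
 t_\tau(z)=\prod_{i=0}^3S_\tau(1+z-T_i)\,S_\tau(1+Q_i-z),\qquad G_\tau(\nu)=\sum_{z=\max T_i}^{\min Q_j}t_\tau(z)\,\e(\nu z),\\
 P_\nu(w)=\prod_i2\sin\pi(w-\theta_i)-\e(\nu)\prod_j2\sin\pi(\phi_j-w).
\end{gather*}
At the integers in the sum, $t_\tau=\tau^4/\prod\{z-T_i\}!\,\{Q_i-z\}!$. At the integers a bounded distance outside this range, $t_\tau$ vanishes when $\tau$ is large. Let $F(X)=\sum D(X\e(-\theta_i))-\sum D(X\e(-\phi_j))$.

\begin{Lemma}\label{lem:level}
Let $I\subset\BR$ be a compact interval, let $d(\nu)$ be the distance from $\nu\in\BC$ to $I$, and let $d_0>0$. Suppose that $F(\e(w))<2\pi\lambda$ whenever $P_\nu(w)=0$ and $d(\nu)\leq d_0$. Then $\max_I|G_\tau|=O(e^{\lambda\tau})$.
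\end{Lemma}

\begin{proof}
By~\eqref{eq:crude}, $|G_\tau(\nu)|\leq e^{C\tau(1+d(\nu))}$. Choose $H>1+\max(|\theta_i|,|\phi_j|)$ so large that $|G_\tau(\nu)|e^{-2\pi H\tau d(\nu)}\leq e^{\lambda\tau}$ whenever $d(\nu)>d_0$. Put
\[
 M_\tau=\sup_{\nu\in\BC}|G_\tau(\nu)|\,e^{-2\pi H\tau d(\nu)} .
\]
Let $m_0$ be a common denominator of the $\theta_i,\phi_j$, and fix the class of $\tau$ modulo $m_0$. We will find a multiple $m$ of $m_0$ such that, for large $\tau$,
\begin{equation}\label{eq:step}
 |G_{\tau+m}(\nu)|\leq M_\tau\,e^{\lambda m+2\pi H(\tau+m)d(\nu)}\qquad\text{whenever }d(\nu)\leq d_0 .
\end{equation}
This gives $M_{\tau+m}\leq\max(e^{\lambda m}M_\tau,e^{\lambda(\tau+m)})$, and the lemma follows by induction.

\emph{Limit functionals.} For $f$ holomorphic near the closed disc $\mathbb D=\{|w|\leq H\}$, put
\[
 \mu_{\tau,\nu}(f)=M_\tau^{-1}e^{-2\pi H\tau d(\nu)}\sum_zt_\tau(z)\,\e(\nu z)\,f(z/\tau).
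\]
For $f=\e(\zeta w)$ the sum is $G_\tau(\nu+\zeta/\tau)$, so $|\mu_{\tau,\nu}(f)|\leq e^{2\pi H|\zeta|}$ for all $\zeta\in\BC$. Cauchy's estimates give $|\mu_{\tau,\nu}(w^k)|\leq3(k+1)H^k$. Any sequence with $\tau\to\infty$ and $d(\nu)\leq d_0$ therefore has a subsequence along which $\nu$ converges and $\mu_{\tau,\nu}$ converges to a functional $\mu$ with the same bounds.

The relation $t_\tau(z+1)\prod\{z+1-T_i\}=t_\tau(z)\prod\{Q_j-z\}$ has no boundary terms. Summing it against $\e(\nu z)f((z+1)/\tau)$ and passing to the limit shows that
\begin{equation}\label{eq:kill}
 \mu(P_\nu f)=0\quad\text{for all }f .
\end{equation}

\emph{Changing the level.} For $v\in\BZ$, consider $\beta_v=t_{\tau+m}(z)/t_\tau(z-v)$ as a function of $w=z/\tau$ and $1/\tau$. It is a product of factors of the form~\eqref{eq:three} and their inverses. So it is meromorphic near $\BC\times\{0\}$, and it is holomorphic at $(w,0)$ unless $w$ lies in $\theta_i+\BZ$ or $\phi_j+\BZ$. At such a point only one of the eight factors of $t_\tau$ matters, and~\eqref{eq:three} shows that $\beta_v$ is holomorphic there for $v=mw$.

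Thus finitely many $\beta_v$ have no common polar point on $\mathbb D\times\{0\}$. By Cartan's theorems there are holomorphic functions $p_v$ near this set with $\sum p_v=1$ and every $p_v\beta_v$ holomorphic. Then $t_{\tau+m}(z)=\sum_v(p_v\beta_v)\,t_\tau(z-v)$. Summing over $z$ gives
\[
 G_{\tau+m}(\nu)=M_\tau e^{2\pi H\tau d(\nu)}\mu_{\tau,\nu}(f_\tau),\qquad f_\tau(w)=\sum_v\e(\nu v)\,(p_v\beta_v)(w+v/\tau,\,1/\tau).
\]
As $\tau\to\infty$, the $f_\tau$ converge near $\mathbb D$ to a function $f$. At $1/\tau=0$ we have $\beta_v=\beta_0\,r^v$, where $r=\prod\sin\pi(\phi_i-w)/\sin\pi(w-\theta_i)$. The zeros of $P_\nu$ avoid the points $\theta_i+\BZ$ and $\phi_j+\BZ$, and near them $\e(\nu)r\equiv1$ modulo $P_\nu$. Hence $f\equiv\beta_0$ modulo $P_\nu$ near each zero.

\emph{The size of the limit.} By~\eqref{eq:limit}, at $1/\tau=0$ we have
\[
 \frac1m\log|\beta_0(w)|=\frac{F(\e(w))}{2\pi}-\Re w\,\log|r(w)| .
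\]
At a zero $w\in\mathbb D$ of $P_\nu$ we have $\log|r|=2\pi\Im\nu$. By compactness there is $\lambda'<\lambda$ such that the right side is less than $\lambda'+2\pi Hd(\nu)$ at all these zeros, for $d(\nu)\leq d_0$. The same inequality holds on small circles around the zeros, and the circles can be chosen locally constant in $\nu$ and independent of $m$.

By~\eqref{eq:kill}, $\mu(f)$ is the value of $\mu$ on the Hermite polynomial that interpolates $\beta_0$ at the zeros inside these circles. Its degree is bounded, and its coefficients are bounded by a constant times the maximum of $|\beta_0|$ on the circles. Therefore
\[
 |\mu(f)|\leq C\,e^{m(\lambda'+2\pi Hd(\nu))},
\]
with $C$ independent of $m$, $\nu$ and $\mu$. Choose $m$ with $Ce^{m\lambda'}<e^{m\lambda}$. If~\eqref{eq:step} failed for arbitrarily large $\tau$, a limit functional would violate this bound.
\end{proof}

\begin{thebibliography}{99}\small
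\bibitem{AK} J.E. Andersen, R. Kashaev, A TQFT from quantum Teichm\"uller theory, Comm. Math. Phys. 330 (2014).
\bibitem{BDKY} G. Belletti, R. Detcherry, E. Kalfagianni, T. Yang, Growth of quantum $6j$-symbols and applications to the volume conjecture, J. Differential Geom. 120 (2022).
\bibitem{BD} S. Bettin, S. Drappeau, Modularity and value distribution of quantum invariants of hyperbolic knots, Math. Ann. 382 (2022).
\bibitem{CM} A. Carrega, B. Martelli, Shadows, ribbon surfaces, and quantum invariants, Quantum Topol. 8 (2017).
\bibitem{CY} Q. Chen, T. Yang, Volume conjectures for the Reshetikhin--Turaev and the Turaev--Viro invariants, Quantum Topol. 9 (2018).
\bibitem{Cos} F. Costantino, $6j$-symbols, hyperbolic structures and the volume conjecture, Geom. Topol. 11 (2007).
\bibitem{CT} F. Costantino, D. Thurston, 3-manifolds efficiently bound 4-manifolds, J. Topol. 1 (2008).
\bibitem{GZ} S. Garoufalidis, D. Zagier, Knots, perturbative series and quantum modularity, SIGMA 20 (2024).
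\bibitem{GR} G. Gasper, M. Rahman, Basic hypergeometric series, 2nd ed., Cambridge University Press, 2004.
\bibitem{GM} S. Gukov, C. Manolescu, A two-variable series for knot complements, Quantum Topol. 12 (2021).
\bibitem{KK} N. Kurokawa, S. Koyama, Multiple sine functions, Forum Math. 15 (2003).
\bibitem{Med} A. Mednykh, On hyperbolic and spherical volumes for knot and link cone-manifolds, in Kleinian groups and hyperbolic 3-manifolds, Cambridge University Press, 2003.
\bibitem{MWYY} Y. Meng, B. Wu, T. Yang, Y. Yang, On the volume conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume, arXiv:2611.08517.
\bibitem{MWY} Y. Meng, B. Wu, Y. Yang, On the Chen--Yang volume conjecture for one-edge 3-manifolds with geodesic boundary, arXiv:2611.39989.
\bibitem{MY} J. Murakami, M. Yano, On the volume of a hyperbolic and spherical tetrahedron, Comm. Anal. Geom. 13 (2005).
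\bibitem{NZ} W. Neumann, D. Zagier, Volumes of hyperbolic three-manifolds, Topology 24 (1985).
\bibitem{Oht} T. Ohtsuki, On the asymptotic expansion of the quantum $\mathrm{SU}(2)$ invariant at $q=\exp(4\pi\sqrt{-1}/N)$ for closed hyperbolic 3-manifolds obtained by integral surgery along the figure-eight knot, Algebr. Geom. Topol. 18 (2018).
\bibitem{Park1} S. Park, Large color $R$-matrix for knot complements and strange identities, arXiv:2004.02087.
\bibitem{Park2} S. Park, Inverted state sums, inverted Habiro series, and indefinite theta functions, arXiv:2106.03942.
\bibitem{PS} P. Putrov, A. Singh, On quantum modularity for geometric 3-manifolds, arXiv:2512.10768.
\bibitem{Shen} C. Shen, The Chen--Yang volume conjecture for long integral fillings of fundamental shadow links, arXiv:2609.11839.
\bibitem{Tur} V. Turaev, Quantum invariants of knots and 3-manifolds, de Gruyter, 1994.
\bibitem{Wh} C. Wheeler, Quantum modularity for a closed hyperbolic 3-manifold, SIGMA 21 (2025), 004, arXiv:2308.03265.
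\bibitem{WY1} K.H. Wong, T. Yang, On the volume conjecture for hyperbolic Dehn-filled 3-manifolds along the figure-eight knot, arXiv:2003.10053.
\bibitem{WY2} K.H. Wong, T. Yang, Relative Reshetikhin--Turaev invariants, hyperbolic cone metrics and discrete Fourier transforms I, Comm. Math. Phys. 400 (2023).
\bibitem{Yos} T. Yoshida, The $\eta$-invariant of hyperbolic 3-manifolds, Invent. Math. 81 (1985).
\bibitem{Zag} D. Zagier, Quantum modular forms, in Quanta of maths, Clay Math. Proc. 11, Amer. Math. Soc., 2010.
\end{thebibliography}

\end{document}
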